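\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage[bookmarks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\rg}{\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bc}{\mathbf{c}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sc}{Sc}

\begin{document}
\title[Systolic Rigidity over a Curved Base]{Systolic Rigidity for Stabilized Scalar Curvature over a Curved Base}
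\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp systolic inequalities, with rigidity, whose model spaces are $S^2\times N$ and $B^2\times N$. Here $N$ is any closed oriented manifold with nonnegative sectional curvature and parallel Ricci tensor, for example a compact symmetric space. The results hold in every dimension and need no spin structure. When $N$ is a torus they reduce to the inequalities of Zhu and of Brendle--Hung. The main step is a deformation which makes a map to $N$ arbitrarily contracting, at the optimal cost in $T^{\rtimes}$-stabilized scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}
This article concerns area and length estimates for manifolds with a lower bound on the stabilized scalar curvature
\[
S(g,\varphi):=R_g-2\Delta_g\varphi-|d\varphi|_g^2
\]
of Perelman \cite{Perelman} and Gromov \cite{Stabilized}. The sharp estimates of Zhu \cite{Zhu} and Brendle--Hung \cite{BH} apply to manifolds that map to a flat torus. We replace the torus by a curved base. By a \emph{model base} we mean a closed, connected, oriented Riemannian manifold $(N,g_N)$ with nonnegative sectional curvature and parallel Ricci tensor. For a smooth map $f:(M,g)\to N$ and a smooth function $\varphi$ on $M$, put
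\[
Q:=S(g,\varphi)-\tr_g(f^*\ric_N).
\]
If $f$ is $1$-Lipschitz, then $Q\ge S(g,\varphi)-R_N$.

\begin{theorem}\label{thm:closed}
Let $(M^n,g)$ be a closed, connected, oriented Riemannian manifold with $n\ge3$, and let $\varphi\in C^\infty(M)$. Let $f:M\to N^{n-2}$ be a smooth map to a model base, and let $\Omega$ be a closed $2$-form with $\int_M\Omega\wedge f^*\vol_N\ne0$. Define
\[
\mathscr{A}(M,g):=\inf\Big\{|\Sigma|:\Sigma\subset M\text{ is an embedded $2$-sphere with }\int_\Sigma\Omega\ne0\Big\}.
\]
If $Q>0$, then such spheres exist, and
\[
\inf_MQ\cdot\mathscr{A}(M,g)\le8\pi .
\]
If equality holds, then $\varphi$ is constant and the universal cover of $M$ is isometric to $S^2(r)\times\tilde N$ for some $r>0$, after rescaling the de Rham factors of $\tilde N$.
\end{theorem}

\begin{theorem}\label{thm:boundary}
Let $(M^n,g)$ be a compact, connected, oriented Riemannian manifold with $n\ge3$, nonempty boundary and outward unit normal $\eta$. Let $\varphi\in C^\infty(M)$. Let $f:M\to N^{n-2}$ be a smooth map to a model base, and let $\Xi$ be a closed $1$-form on $\p M$ with $\int_{\p M}\Xi\wedge f^*\vol_N\ne0$. Define
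\[
\sigma(M,g):=\inf\Big\{|\gamma|:\gamma\subset\p M\text{ is a closed curve with }\int_\gamma\Xi\ne0\Big\}.
\]
If $Q\ge0$ on $M$ and $H_\varphi:=H_{\p M}+\la\nabla\varphi,\eta\rg>0$ on $\p M$, then
\[
\inf_{\p M}H_\varphi\cdot\sigma(M,g)\le2\pi .
\]
If equality holds, then $\varphi$ is constant and the universal cover of $M$ is isometric to $B^2(r)\times\tilde N$ for some $r>0$, after rescaling the de Rham factors of $\tilde N$.
\end{theorem}

The products $S^2(r)\times N$ and $B^2(r)\times N$ attain equality. As an illustration, consider a metric on $S^2\times S^k$ with $R\ge2+k(k-1)$ for which the projection to the unit sphere $S^k$ is $1$-Lipschitz. Theorem \ref{thm:closed} shows that its spherical $2$-systole is at most $4\pi$. Nothing is assumed about the other projection.

For $N=T^{n-2}$ and $n\le7$, the inequality in Theorem \ref{thm:boundary} is due to Brendle and Hung \cite{BH}. In the same setting, and for constant $\varphi$, Theorem \ref{thm:closed} goes back to Bray, Brendle and Neves \cite{BBN} and Zhu \cite{Zhu}. Y.~Wang \cite{Wang} proved the stabilized rigidity statements in this setting, and asked whether other classical rigidity theorems have stabilized versions. That paper is our starting point. Richard \cite{Richard} and Gromov and Zhu \cite{GZ} obtained area bounds from wide bands and cubes. Applied to a curved base, these lose a dimensional constant. For recent $2$-systole estimates in higher dimensions, see Bi--Zhu \cite{BZ} and Wang--Xie \cite{WX}. Dirac operators give bounds for the stable $2$-systole \cite{Stryker,CHZ}, but such a bound does not by itself produce a surface of small area.

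The term $\tr_g(f^*\ric_N)$ is familiar from Llarull's theorem \cite{Llarull} and its extensions to symmetric spaces \cite{GS,Symmetric}. These rely on index theory. For spheres, the spin assumption in the Lipschitz form of the theorem was recently removed in \cite{WWXZ}. Our next result shows that the scalar curvature in excess of Llarull's bound passes, without loss, to the fiber. We say that $N$ satisfies \eqref{eq:star} if
\begin{equation}\label{eq:star}\tag{$*$}
\sum_{i\ne j}x_ix_j\,K_N(e_i,e_j)\le\sum_ix_i^2
\end{equation}
for every orthonormal frame $(e_i)$ and all $x_i\ge0$. Since $2x_ix_j\le x_i^2+x_j^2$, this holds if $K_N\ge0$ and $\ric_N\le g_N$. Throughout, $|df|$ is the Hilbert--Schmidt norm.

\begin{theorem}\label{thm:descent}
Let $M$ and $N$ be closed, connected, oriented Riemannian manifolds with $2\le\dim M-\dim N\le4$, and suppose that $N$ satisfies \eqref{eq:star}. Let $f:M\to N$ and $\varphi,V:M\to\bR$ be smooth, with
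\[
S(g,\varphi)>V+|df|^2 .
\]
Then there is a smooth, closed, oriented submanifold $\Sigma\subset M$, homologous to a regular fiber of $f$, with a metric $\hat g\ge g|_\Sigma$ and a function $\psi$ such that $S(\hat g,\psi)>V$ on $\Sigma$.
\end{theorem}

Let $a$ be a nonzero integral homology class of a Riemannian manifold $Y$. Following Gromov \cite{Stabilized}, let $\Sc^\rtimes(a)$ be the supremum of $\inf_XS(g,\varphi)$ over all closed oriented $(X,g,\varphi)$ with a smooth $1$-Lipschitz map to $Y$ representing $a$.

\begin{corollary}\label{cor:product}
If $a$ has degree $2$, $3$ or $4$ and $N$ is a model base, then
$\Sc^\rtimes(a\times[N])=\Sc^\rtimes(a)+R_N$.
\end{corollary}

All of these results rest on the following deformation theorem.

\begin{theorem}\label{thm:deform}
Let $M$ and $N$ be closed, connected Riemannian manifolds, and suppose that $N$ satisfies \eqref{eq:star}. Let $f,\varphi,V$ be smooth, with $S(g,\varphi)>V+|df|^2$. Then there are metrics $g'\ge g$, functions $\varphi'$ and maps $f'$ homotopic to $f$ such that $S(g',\varphi')>V$ and $\sup_M|df'|_{g'}$ is arbitrarily small.
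\end{theorem}

The theorem is suggested by a formal calculation, similar to M\"uller's for the harmonic Ricci flow \cite{Muller}. Fix the measure $e^\varphi d\vol_g$, and let $\p_tg=f^*g_N$ and $\p_tf=\tau_\varphi(f)$, the weighted tension field. Then
\[
\p_t\big(S-|df|^2\big)=|\tau_\varphi(f)|^2+|\nabla df|^2+\sum_ix_i^2-\sum_{i\ne j}x_ix_jK_N(e_i,e_j),
\]
where the $x_i$ are the squared singular values of $df$. We do not know whether this flow exists for all time, and we do not use it. We replace it by a discrete scheme that solves only scalar elliptic equations. Graph deformations of this kind go back to Schoen and Yau \cite{SY}. The measure-preserving version, its extension to a general slope function, and the idea of treating the coordinates of a map one at a time are taken from the OpenAI preprints \cite{OA1,OA2}. The additional task here is to keep the map on $N$ without losing the sharp constant.

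\begin{remark}
Our hypotheses involve the energy density of $f$. The method does not reach maps that are only area non-increasing, and we make no claim about that case.
\end{remark}

Section \ref{sec:deform} proves Theorem \ref{thm:deform}, and Section \ref{sec:slicing} proves Theorem \ref{thm:descent}. Sections \ref{sec:closed} and \ref{sec:closed-rigid} treat the inequality and the equality case in Theorem \ref{thm:closed}. Sections \ref{sec:boundary} and \ref{sec:boundary-rigid} do the same for Theorem \ref{thm:boundary}. Appendix \ref{sec:appendix} contains the curvature calculation and the existence result for a single graph deformation.

\section{The Deformation Theorem}\label{sec:deform}
Let $n=\dim M$. We write $d\mu=e^\varphi d\vol_g$, let $\dv_\mu$ be the divergence with respect to $\mu$, and put $\Delta_\varphi=\dv_\mu\nabla$. For $\zeta>0$ we have
\begin{equation}\label{eq:weight}
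S(g,\varphi+2\log\zeta)=S(g,\varphi)-4\zeta^{-1}\Delta_\varphi\zeta .
\end{equation}

We first fix some constants. Choose $\alpha>1$ with $S(g,\varphi)>V+\alpha|df|^2$. Embed $N$ isometrically in $\bR^q$, with second fundamental form $\mathrm{II}$. For a linear map $T:\bR^n\to T_yN$, put $G=T^*g_N$ and $B=\mathrm{II}(T\cdot,T\cdot)$. The Gauss equation and \eqref{eq:star} give $|\tr B|^2-|B|^2\le|G|^2$. Hence there is $\delta\in(0,\frac14)$ such that
\begin{equation}\label{eq:delta}
\alpha|G|^2-\frac{|\tr B|^2}{1-2\delta}+(1-\delta)|B|^2\ge\delta|T|^4
\end{equation}
for all $T$. Choose $r,C_0>0$ so that the nearest point projection $\pi$ onto $N$ is smooth on the closed $2r\sqrt q$-neighborhood of $N$, with $\|d\pi_y\|_{\rm op}^2\le1+C_0\dist(y,N)\le\frac32$ there. Put
\[
A=\max\{\alpha,\ 8n/(\delta r^2),\ 8nC_0^2\}.
\]

Given $\ve\in(0,1]$ and $L\ge0$, a \emph{profile} is a smooth nondecreasing function $c:[0,\infty)\to[\alpha,A]$ that is constant near $0$, equals $A$ on $[L,\infty)$, and satisfies $sc'(s)\le\ve c(s)$. Its energy density is
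\[
\Psi(s)=2\int_0^sxc(x)\,dx,\qquad As^2-AL^2\le\Psi(s)\le As^2 .
\]
The value $\alpha$ will give the sharp constant, and the value $A$ will control large gradients. For $t>0$ and $u\in C^\infty(M)$, put $s=|du|_g$ and
\begin{equation}\label{eq:step}
\begin{aligned}
W&=(1+tc(s)^2s^2)^{1/2},& p&=\dv_\mu\big(c(s)W^{-1}\nabla u\big),\\
g^+&=g+tc(s)^2du\otimes du,\quad&\varphi^+&=\varphi-\log W .
\end{aligned}
\end{equation}
This operation preserves $\mu$, and $s^+:=|du|_{g^+}=s/W$.

\begin{lemma}\label{lem:step}
Suppose that $w\in C^\infty(M)$ and $\varrho>0$ satisfy $2At|dw|^2\le\delta\varrho^2$. Then there is $u\in C^\infty(M)$ with $|u-w|\le\min\{t|p|,2\varrho\}$ and
\begin{align*}
S(g^+,\varphi^+)-S(g,\varphi)\ge{}&(1-\delta)tp^2+tc(s)^2W^{-4}|D^2u|^2+|\omega\,du-dw|^2\\
&+\Psi(s^+)-\Psi(|dw|)+2c(s^+)(s^+)^2(W-1),
\end{align*}
where $\omega$ is a function with $W^{-1}\le\omega\le1$.
\end{lemma}

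\begin{proof}
By Lemma \ref{lem:existence} we can solve $tp=\varrho\tan((u-w)/\varrho)$ with $|u-w|<\pi\varrho/2$. This gives the bound on $u-w$, and $t\,dp=(1+t^2p^2/\varrho^2)(du-dw)$. Since $2c(s)W^{-1}\la du,du-dw\rg\ge-2A|dw|^2$, Lemma \ref{lem:identity} gives
\[
S(g^+,\varphi^+)-S(g,\varphi)\ge(1-\delta)tp^2+\frac{tc(s)^2}{W^4}|D^2u|^2+\frac{2c(s)}{W}\la du,du-dw\rg .
\]
Define $s_*=\omega s$ by $c(s_*)s_*=c(s)s/W$, taking $\omega=1$ if $s=0$. Then $s^+\le s_*\le s$. The function $\xi\mapsto\Psi(|\xi|)$ has gradient $2c(|\xi|)\xi$ and Hessian at least $2$. Therefore
\[
\frac{2c(s)}{W}\la du,du-dw\rg\ge2c(s_*)s_*(s-s_*)+\Psi(s_*)-\Psi(|dw|)+|\omega\,du-dw|^2 .
\]
The first two terms on the right add up to at least $\Psi(s^+)+2c(s^+)s^+(s-s^+)$, and $s-s^+=s^+(W-1)$.
\end{proof}

We will apply Lemma \ref{lem:step} to each coordinate of $f$. Different coordinates then see different values of $c$. The next lemma makes this discrepancy small. From now on, $C$ denotes constants that depend only on $n,N,\alpha$, while $C'$ may also depend on the number $\ve_1$ below and on the choices made in the lemma.

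\begin{lemma}\label{lem:coordinates}
For every $\ve_1\in(0,1)$ there are an integer $m$, a number $\ve\in(0,\ve_1/A]$, and a linear isometric inclusion $\bR^q\subset\bR^K$, $K=mq$, with the following properties. Every $y\in\bR^q$ has coordinates $|y_a|\le|y|/\sqrt m$. Moreover, let $c$ be a profile, let $T=(T_a):\bR^n\to\bR^q$ be linear, and let $s_1,\dots,s_K\ge0$. Put $\bar c=c(|T|/\sqrt m)$ and $\bc=\operatorname{diag}(c(s_a))$. Then
\[
|T|\,|\bc y-\bar cy|\le\Big(\ve_1|T|+C'\sum_a\big|s_a-|T_a|\big|\Big)|y|\qquad\text{for all }y\in\bR^q .
\]
\end{lemma}

\begin{proof}
Choose $m$ with $A\sqrt{q/m}\le\ve_1/2$. Let $\xi_1,\dots,\xi_K$ be the union of $m$ generic orthonormal bases of $\bR^q$, so that any $q$ of these vectors are independent. Put $y_a=\la\xi_a,y\rg/\sqrt m$. By compactness there is $\lambda\in(0,1)$ such that, for every $T$, all but at most $q$ indices satisfy $|T_a|\ge\lambda|T|/\sqrt m$. For these indices, $\lambda^\ve\bar c\le c(|T_a|)\le\bar c$ and $|T_a|\,|c(s_a)-c(|T_a|)|\le2A\big|s_a-|T_a|\big|$. The other indices contribute at most $A\sqrt{q/m}\,|y|$ to $|\bc y-\bar cy|$. It remains to choose $\ve$ so small that $A(1-\lambda^\ve)\le\ve_1/2$.
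\end{proof}

We extend $\pi$ to a neighborhood of $N$ in $\bR^K$ by first projecting orthogonally to $\bR^q$. Its derivative bounds are unchanged. For $u:M\to\bR^K$, put $E(g,u)=\sum_a\Psi(|du_a|_g)$.

Suppose that $tA^2|df|_g^2\le4n$. We define a \emph{sweep} as follows. Start with $(g_0,\varphi_0)=(g,\varphi)$. For $a=1,\dots,K$, apply Lemma \ref{lem:step} to $(g_{a-1},\varphi_{a-1})$ with $w=f_a$ and $\varrho=r/\sqrt m$. This is allowed because $g_{a-1}\ge g$ and $2At|df_a|^2\le8n/(Am)\le\delta\varrho^2$. Denote the output by $u_a$ and $(g_a,\varphi_a)$, and the associated quantities by $s_a,s_a^+,W_a,p_a,\omega_a$ and $c_a=c(s_a)$. Since $|u-f|\le2r\sqrt q$, we can put
\[
g'=g_K,\qquad\varphi'=\varphi_K,\qquad f'=\pi(u).
\]
Then $g'\ge g$, the measure $\mu$ is unchanged, and $f'$ is homotopic to $f$. Let
\[
\Lambda=\big(S(g',\varphi')-E(g',f')\big)-\big(S(g,\varphi)-E(g,f)\big).
\]

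\begin{proposition}\label{prop:sweep}
There are $\ve_1,\beta_0>0$, depending only on $n,N,\alpha$, such that the following statements hold.
\begin{enumerate}[(i)]
\item If $c\equiv A$, then $tA^2|df'|^2_{g'}\le2n$ and $\Lambda\ge0$.
\item For each $L$ there is $t_0>0$, independent of $g,\varphi,f$ and of the profile, such that if $t\le t_0$, then $tA^2|df'|^2_{g'}\le2n$ and
\[
\Lambda\ge\dv_\mu Y+|Y|^2_{g'}+\beta_0t|df'|_{g'}^4
\]
for some smooth vector field $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $X=u-f$ and $z=u-f'$. Then $z$ is normal to $N$ at $f'$, and $|z|\le|X|\le t|p|$. Summing the inequalities of Lemma \ref{lem:step} gives
\begin{equation}\label{eq:sum}
\Lambda\ge(1-\delta)t|p|^2+\cH+\Gamma-\big(E(g',f')-E(g',u)\big).
\end{equation}
Here
\[
\cH=\sum_a\big(tc_a^2W_a^{-4}|D^2u_a|^2+|\omega_adu_a-df_a|^2\big),
\]
with the $a$-th summand computed in $g_{a-1}$, and
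\begin{align*}
\Gamma={}&\sum_a\big(\Psi(|df_a|_g)-\Psi(|df_a|_{g_{a-1}})\big)+\sum_a\big(\Psi(s_a^+)-\Psi(|du_a|_{g'})\big)\\
&+\sum_a2c(s_a^+)(s_a^+)^2(W_a-1).
\end{align*}
Every summand in $\Gamma$ is nonnegative.

\medskip\noindent\emph{Step 1: an estimate valid at every point.}
Assume $tA^2KL^2\le\frac13$. In case (i) we take $L=0$, so this is no restriction. Put $e=|du|^2_{g'}$. We have $1-W_a^{-2}=tc_a^2(s_a^+)^2$, so $W_a\le2$ whenever $s_a^+<L$. Discarding the first sum in $\Gamma$, we get
\[
\Gamma\ge A\sum_a(s_a^+)^2(2W_a-1)-Ae-C'L^2 .
\]
Let $x_1,\dots,x_n\in[0,1)$ be the eigenvalues of $g'-g$ with respect to $g'$. Since $(1-W^{-2})(2W-1)\ge\log W^2$ for $W\ge1$,
\[
tA^2\sum_a(s_a^+)^2(2W_a-1)\ge\log\frac{\det g'}{\det g}=-\sum_i\log(1-x_i)\ge\sum_ix_i+\frac1{2n}\Big(\sum_ix_i\Big)^2 .
\]
Moreover $c_a=A$ whenever $|du_a|_{g'}\ge L$, so
\begin{equation}\label{eq:trace}
n\ge\sum_ix_i=t\sum_ac_a^2|du_a|^2_{g'}\ge tA^2(e-KL^2).
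\end{equation}
It follows that $\Gamma\ge\frac{tA^3}{4n}e^2-C'L^2$. On the other hand, $|df'|^2_{g'}\le(1+C_0|z|)e$, and hence
\[
E(g',f')-E(g',u)\le C_0At|p|e+KAL^2\le\tfrac14t|p|^2+C_0^2tA^2e^2+KAL^2 .
\]
By the choice of $A$,
\begin{equation}\label{eq:crude}
\Lambda\ge\tfrac12t|p|^2+\cH+\frac{tA^3}{8n}e^2-C'L^2 .
\end{equation}
Also \eqref{eq:trace} gives $tA^2|df'|^2_{g'}\le\frac32(n+\frac13)\le2n$. This proves (i) and the gradient bound in (ii).

\medskip\noindent\emph{Step 2: the sharp estimate where the metric changes little.}
From now on, norms and derivatives refer to $g$ unless indicated. Let $\ve_2\in(0,1)$ be small, and consider the region where $t|du|^2\le2\ve_2^2$. Put
\[
\cD=t|p|^2+t|D^2u|^2+|dX|^2+t|du|^4 .
\]
We write $\gtrsim$ and $\approx$ for inequality and equality up to an error of size at most $(C\ve_1+C'\ve_2)\cD$. In particular, terms bounded by $C'\sqrt t\,|du|\,\cD$ may be discarded.

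We have $|df'|+|dz|\le C|du|$. The identity $dz=(I-d\pi_u)dX+(d\pi_f-d\pi_u)df$ gives
\begin{equation}\label{eq:dz}
|dz|\le C(|dX|+|X||du|)\le C\sqrt{\cD}.
\end{equation}
Recall that $g_a-g=t\sum_{b\le a}c_b^2du_b\otimes du_b$. Using $sc'(s)\le A$ and induction on $a$, we find
\[
|g_a-g|\le C't|du|^2,\qquad|D(g_a-g)|\le C't|du||D^2u| .
\]
Furthermore, $\nabla^{g_a}u_b-\nabla u_b$ is a linear combination of $\nabla u_1,\dots,\nabla u_K$ with coefficients bounded by $C't|du|^2$. With $\bc=\operatorname{diag}(c_a)$, these bounds imply
\begin{equation}\label{eq:H}
\cH\gtrsim t|\bc D^2u|^2+\tfrac13|dX|^2
\end{equation}
and
\[
\big|p-\bc\la d\varphi,du\rg\big|\le C|D^2u|+C'\ve_2^2\big(|D^2u|+|\la d\varphi,du\rg|\big).
\]
For small $\ve_2$, the last inequality controls $\la d\varphi,du\rg$. Regarding $f'$ as a map to $\bR^q$, we obtain
\begin{equation}\label{eq:second}
|D^2f'|+|\la d\varphi,df'\rg|\le C(|p|+|D^2u|+|du|^2).
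\end{equation}

Put $G=f'^*g_N$, $B=\mathrm{II}(df',df')$ and $\bar c=c(|df'|/\sqrt m)$. The normal part of $D^2f'$ is $B$. We apply Lemma \ref{lem:coordinates} with $T=df'$, noting that $\big|s_a-|df'_a|\big|\le|dz|+C't|du|^3$. There are three terms to estimate.

\emph{The term $\Gamma$.} For a covector $\xi$ with $|\xi|\le2|du|$ and for $i\le j$, Taylor expansion gives
\[
\Psi(|\xi|_{g_i})-\Psi(|\xi|_{g_j})\approx t\,c(|\xi|)\sum_{i<b\le j}c_b^2\la\xi,du_b\rg^2 .
\]
If $|df_a|\le2|du|$, replacing $\xi=df_a$ by $du_a$ on the right costs at most $C't|du|^3|dX|$. If $|df_a|>2|du|$, then $|dX|\ge|du|$, and the resulting lower bound holds because the left side is nonnegative. Thus the three sums in $\Gamma$ supply the terms with $b<a$, $b>a$ and $b=a$ in
\begin{equation}\label{eq:Gamma}
\Gamma\gtrsim t\sum_{a,b}c_ac_b^2\la du_a,du_b\rg^2\approx t\bar c^3|G|^2 .
\end{equation}
In the last step we used \eqref{eq:dz} and Lemma \ref{lem:coordinates} to replace $\sum c_adu_a\otimes du_a$ by $\bar cG$ and $\sum c_b^2du_b\otimes du_b$ by $\bar c^2G$.

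\emph{The Hessian term.} Since $B$ takes values in $\bR^q$ and $u=f'+z$,
\begin{align*}
t|\bc D^2u|^2&\ge2t\bar c\la D^2u,\bc B\rg-t\bar c^2|B|^2\\
&\approx2t\bar c^2\la D^2u,B\rg-t\bar c^2|B|^2=t\bar c^2|B|^2+2t\bar c^2\la D^2z,B\rg .
\end{align*}
By \eqref{eq:second}, $|\dv_\mu(\bar c^2B)|\le C|du|(|p|+|D^2u|+|du|^2)$. Together with \eqref{eq:dz}, this gives
\begin{equation}\label{eq:Hess}
t|\bc D^2u|^2\gtrsim t\bar c^2|B|^2+2\dv_\mu Y_1,\qquad Y_1=t\bar c^2\sum_aB_a(\nabla z_a,\cdot)^\sharp .
\end{equation}

\emph{The projection term.} Put $Z_a=c(|df'_a|)\nabla f'_a$ and $Y_2=\sum_az_aZ_a$. By convexity of $\xi\mapsto\Psi(|\xi|_{g'})$,
\begin{align*}
E(g',u)-E(g',f')&\ge2\sum_ac(|df'_a|_{g'})\la df'_a,dz_a\rg_{g'}\\
&\approx2\sum_adz_a(Z_a)=2\dv_\mu Y_2-2\sum_az_a\dv_\mu Z_a .
\end{align*}
We have $|\dv_\mu Z_a-c(|df'_a|)\Delta_\varphi f'_a|\le\ve A|D^2f'_a|$. By Lemma \ref{lem:coordinates} and \eqref{eq:second}, $\sum_az_a\dv_\mu Z_a\approx\bar c\la z,\Delta_\varphi f'\rg=\bar c\la z,\tr B\rg$. Since $|z|\le t|p|$, we conclude that
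\begin{equation}\label{eq:proj}
E(g',u)-E(g',f')\gtrsim2\dv_\mu Y_2-(1-2\delta)t|p|^2-\frac{t\bar c^2|\tr B|^2}{1-2\delta}.
\end{equation}

Now insert \eqref{eq:H}, \eqref{eq:Gamma} and \eqref{eq:proj} into \eqref{eq:sum}, and apply \eqref{eq:Hess} to the fraction $1-\delta$ of the Hessian term. Put $Y_0=2(1-\delta)Y_1+2Y_2$. Since $\bar c\ge\alpha>1$, inequality \eqref{eq:delta} gives
\[
\Lambda\gtrsim\dv_\mu Y_0+\delta t\big(|p|^2+|D^2u|^2+|df'|^4\big)+\tfrac13|dX|^2 .
\]
Finally $t|df'|^4\approx t|du|^4$ by \eqref{eq:dz}, so
\begin{equation}\label{eq:fine}
\Lambda\gtrsim\dv_\mu Y_0+\delta\cD .
\end{equation}
Because $\la z,df'\rg=0$, Lemma \ref{lem:coordinates} gives $|Y_2|\le\ve_1|z||df'|$. Hence
\begin{equation}\label{eq:Y}
|Y_0|\le C(\ve_1+\ve_2)\sqrt t\,|du|\sqrt\cD .
\end{equation}

\medskip\noindent\emph{Step 3: combining the two estimates.}
We have $g'\le g+tA^2\sum_adu_a\otimes du_a$. So, where $t|du|^2\ge\ve_2^2$, we have $te\ge\ve_2^2/(1+A^2\ve_2^2)$. If $t$ is small, then \eqref{eq:crude} implies at these points that
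\begin{equation}\label{eq:crude2}
\Lambda\ge\tfrac12t|p|^2+\cH+\frac{t}{16n}e^2 .
\end{equation}
Put $\delta'=\min\{\delta,1/(16n)\}$. By \eqref{eq:H}, we get $\Lambda\gtrsim\delta'\cD$ where $\ve_2^2\le t|du|^2\le2\ve_2^2$. Let $\chi$ be a fixed cutoff function of $t|du|^2/\ve_2^2$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $Y=\chi Y_0$. Since $|d\chi|\le Ct|du||D^2u|/\ve_2^2$, estimate \eqref{eq:Y} shows that $d\chi(Y_0)\approx0$ and $|Y|^2_{g'}\approx0$. Combining with \eqref{eq:fine}, we obtain
\[
\Lambda\gtrsim\dv_\mu Y+|Y|^2_{g'}+\delta'\cD\qquad\text{where }t|du|^2\le2\ve_2^2 .
\]
Choose first $\ve_1$ and then $\ve_2$ so that the error is at most $\frac12\delta'\cD$, and then choose $t_0$. Outside this region, $Y=0$ and \eqref{eq:crude2} applies. Since $\cD\ge te^2$ and $|df'|^2_{g'}\le\frac32e$, statement (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deform}]
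Fix $\ve_1$, and hence $K$ and $\ve$, as in Proposition \ref{prop:sweep}. For $L$ large there is a profile $c^0$ that equals $\alpha$ on $[0,\sup|df|]$. For this profile $E(g,f)=\alpha|df|^2$, so $S-E\ge V+\beta$ for some $\beta>0$. Choose $\gamma>0$ with $\gamma A^2/(4\beta_0)<\beta$. Then choose $t\le t_0$ such that $tA^2|df|^2\le4n$ and $J=1/(\gamma t)$ is an integer. The functions $c^i=(1-i/J)c^0+(i/J)A$ are profiles with the same $\ve$ and $L$.

For $i=0,\dots,J-1$, perform a sweep with the profile $c^i$, and then change the weight as follows. In the metric $g'$,
\[
\int_M\big(4|d\zeta|^2+(\dv_\mu Y+|Y|^2)\zeta^2\big)d\mu=\int_M\big(3|d\zeta|^2+|\nabla\zeta-\zeta Y|^2\big)d\mu\ge0 .
\]
Let $\zeta>0$ be the first eigenfunction of this quadratic form, and replace $\varphi'$ by $\varphi'+2\log\zeta$. By \eqref{eq:weight}, the sweep and the change of weight together increase $S-E$ by at least $\beta_0t|df'|^4$ at every point. Passing from $c^i$ to $c^{i+1}$ increases $E$ by at most
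\[
\gamma tA|df'|^2\le\beta_0t|df'|^4+\frac{\gamma^2A^2t}{4\beta_0}.
\]
The total loss in $J$ steps is less than $\beta$. We arrive at data with $S>V+A|df|^2$ and $tA^2|df|^2\le2n$.

Now keep $c\equiv A$, double $t$, and perform a sweep. By Proposition \ref{prop:sweep}(i), both inequalities hold for the new data and the new $t$. Repeating this makes $\sup|df|$ as small as we wish.
\end{proof}

\section{Proof of Theorem \ref{thm:descent}}\label{sec:slicing}
Once $f$ is very contracting, we can slice by $\mu$-bubbles as in \cite{Four,GZ}. In dimensions above seven the slices may be singular. Brendle--Wang \cite{BW} and Bi--Zhu \cite{BZ} deal with this by blowing up the metric along the singular set. In \cite{OA1}, the remaining coordinates are moved away from the target value near that set. We give a complete argument that draws on both ideas.

Let $\ell\in\{2,3,4\}$ be the dimension of the fiber. For a map $\Phi$ to a Euclidean space, put
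\[
\cP(\Phi)=|\Phi|^2-2\|d\Phi\|,
\]
where $\|\cdot\|$ is the trace norm. An \emph{admissible triple of rank $j$} consists of an oriented embedded submanifold $X^{\ell+j}\subset M$ without boundary, possibly noncompact, a function $\varphi\in C^\infty(X)$, and a smooth proper map $\Phi:X\to\bR^j$, such that
\[
S(X,\varphi)+\cP(\Phi)>V,\qquad|d\Phi|=o(|\Phi|^2)\ \text{ as }|\Phi|\to\infty .
\]
Here $X$ carries the induced metric. The \emph{class} of the triple is the class in $H_\ell(M;\mathbb Z)$ of a regular fiber of $\Phi$. If $j=0$, then $X$ is closed and $S(X,\varphi)>V$.

We will use the following \emph{truncation}. Suppose that $\|d\Phi\|\le|\Phi|^2/100$ where $|\Phi|\ge R_0$. Let $\chi$ be a cutoff with $\chi=0$ on $[0,R_0]$ and $\chi=1$ on $[R_0+1,\infty)$. For large $R$, put
\[
\lambda(x)=1+\chi(x)\frac{x/R}{(1-x/R)^2},\qquad\Phi^R=\lambda(|\Phi|)\Phi\quad\text{on }\{|\Phi|<R\}.
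\]
We have $\|d\Phi^R\|\le(\lambda+|\Phi|\lambda')\|d\Phi\|$, and $0\le x\lambda'\le\lambda^2-1$ for $x\ge R_0+1$. Hence $\cP(\Phi^R)\ge\cP(\Phi)$, up to an error $O(1/R)$ supported in $\{|\Phi|\le R_0+1\}$. Also $\|d\Phi^R\|\le|\Phi^R|^2/20$ where $|\Phi|\ge R_0$. Finally, $|d\Phi^R|=o(|\Phi^R|^2)$ as $|\Phi|\to R$, because $\lambda'=o(\lambda^2)$.

\begin{proposition}\label{prop:slicing}
For every admissible triple of rank $j\ge1$ there is an admissible triple of rank $j-1$ with the same class.
\end{proposition}

\begin{proof}
\emph{Step 1: the hypersurface.}
Truncate at a large regular value $R$ of $|\Phi|$. We may then assume that $X$ is the interior of a compact manifold $\bar X$, that $\varphi$ is smooth on $\bar X$, and that $\Phi=\lambda F$. Here $F$ is smooth on $\bar X$ with $|F|=R$ on $\p\bar X$, and $\lambda\to\infty$ at $\p\bar X$. Write $\Phi=(\Phi_1,\Phi')$.

Exhaust $X$ by compact domains $X_i$. Let $E_i$ minimize
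\[
\int_{\p^*E}e^\varphi+\int_E\Phi_1e^\varphi
\]
among sets of locally finite perimeter that agree with $\{F_1<0\}$ outside $X_i$. The integrals are taken over a neighborhood of $X_i$; after a rotation of $\bR^j$ we may assume by the coarea formula that $\{F_1<0\}$ has finite perimeter if $j\ge2$, and for $j=1$ we take $X_i$ to contain $\{F_1=0\}$. (For the former assertion we first translate the untruncated map slightly so that $0$ is a regular value; the strict inequality persists on the compact set that survives the truncation.)

Let $x_0\in\p\bar X$ with $F_1(x_0)>0$, and put $\vartheta=\dist(\cdot,\p\bar X)+\dist(\cdot,x_0)^2$. On a small sublevel set $U$ of $\vartheta$ we have $F_1>0$ and $\Phi_1>\dv_\mu(\nabla\vartheta/|\nabla\vartheta|)$. The divergence theorem shows that removing $E_i\cap U$ lowers the functional, unless this set is null. So every $E_i$ avoids $U$. In the same way, every $E_i$ contains a fixed neighborhood of each boundary point where $F_1<0$.

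A subsequence converges to a local minimizer $E$. Its boundary $\p E\subset X$ is the union of a smooth hypersurface $\Sigma$, of dimension $d=\ell+j-1$, and a closed singular set $Z$. The set $Z$ has Hausdorff dimension at most $d-7$, and it is empty if $d\le6$; see \cite{Federer,Maggi}. The set $\p E$ accumulates at $\p\bar X$ only where $F_1=0$. Hence $\Phi'$ is proper on $\p E$, and $|d\Phi'|=o(|\Phi'|^2)$ at infinity on $\p E$. For a regular value $b$ of $\Phi_1$, the map $\Phi'$ is also proper on the support of the current $[E]-[\{\Phi_1<b\}]$. Slicing this current shows that almost every fiber of $\Phi'|_{\p E}$, suitably oriented, represents the class of the triple.

On $\Sigma$, the weighted mean curvature is $-\Phi_1$. The Gauss equation reads
\[
S(\Sigma,\varphi)=S(X,\varphi)-2(\ric_X-D^2\varphi)(\nu,\nu)+\Phi_1^2-|h_\Sigma|^2 .
\]
We also have $\|d\Phi\|\ge|d\Phi_1(\nu)|+\|d\Phi'|_{T\Sigma}\|$. The second variation formula therefore gives
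\begin{equation}\label{eq:stability}
\int_\Sigma\Big(2|d\zeta|^2+\big(S(\Sigma,\varphi)+\cP(\Phi'|_\Sigma)-V\big)\zeta^2\Big)e^\varphi\ge\int_\Sigma\big(S(X,\varphi)+\cP(\Phi)-V\big)\zeta^2e^\varphi
\end{equation}
for $\zeta\in C_c^\infty(\Sigma)$. If $j=1$, then $\Sigma$ is closed and smooth, and we pass directly to Step 3.

\medskip\noindent\emph{Step 2: removing the singular set.}
Let $j\ge2$. The set $\Phi'(Z)$ is closed, and it has measure zero because $d-7<d-\ell$. For small $y\in\bR^{d-\ell}$, put $P=(\Phi'-y)^R$ on $\Sigma_y=\Sigma\cap\{|\Phi'-y|<R\}$. The coefficient on the right side of \eqref{eq:stability} is positive and continuous on $X$. We can thus choose $R$ large, and then a small closed ball $\mathcal B$ near $0$ and disjoint from $\Phi'(Z)$, so that for some $\beta>0$
\begin{equation}\label{eq:stability2}
\int\Big(2|d\zeta|^2+\big(S(\Sigma,\varphi)+\cP(P)-V\big)\zeta^2\Big)e^\varphi\ge2\beta\int\zeta^2e^\varphi
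\end{equation}
for all $y\in\mathcal B$ and $\zeta\in C_c^\infty(\Sigma_y)$. All the sets $\Sigma_y$ lie in the compact set $D=\p E\cap\{|\Phi'|\le R+1\}$. If $Z\cap D$ is empty, we take a generic $y$ and put $\hat\Sigma=\Sigma_y$ and $\hat\Phi=P$.

Otherwise $d\ge7$. Embed $\bar X$ isometrically in a Euclidean space. Then $\Sigma\cap D$ has bounded mean curvature vector, and its area in a ball of radius $s$ is at most $Cs^d$. In this step, constants are independent of $y$ and of a small parameter $\theta>0$. Cover $Z\cap D$ by finitely many open Euclidean balls, centered on $Z\cap D$, whose radii satisfy $\sum r_i^{d-6}\le\theta$. Let $d_i$ be the Euclidean distance to the $i$-th center. Fix a smooth function $\Theta:(1,\infty)\to[0,\infty)$ that equals $(x-1)^{-4}$ near $1$ and vanishes on $[2,\infty)$. Define
\[
w_0=\sqrt\theta+\sum_ir_i^{d-6}d_i^{3-d},\qquad w_1=\sum_ir_i^{-3}\Theta(d_i/r_i),\qquad w=w_0+w_1 .
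\]
Put $\rho=\sqrt{1+w}$, and let
\[
\hat\Sigma=\Sigma_y\cap\{d_i>r_i\text{ for all }i\},\qquad\hat\Phi=\rho P .
\]

We have $|\Theta'|\le C(1+\Theta)^{4/3}$, and the $i$-th term of $w_0$ is at least $2^{3-d}r_i^{-3}$ where $d_i\le2r_i$. Hence $|dw_1|\le Cw^{4/3}$. On $\bigcup_i\{d_i\le2r_i\}$, the function $|P|$ has a uniform positive lower bound, and $w\to\infty$ uniformly as $\theta\to0$. It follows that $\hat\Phi$ is proper and that $|d\hat\Phi|=o(|\hat\Phi|^2)$ at infinity. Its zero set is the fiber of $\Phi'|_{\p E}$ over $y$.

Next,
\[
\cP(\hat\Phi)-\cP(P)\ge w|P|^2-2(\rho-1)\|dP\|-\rho^{-1}|P|\big(|dw_0|+|dw_1|\big).
\]
For small $\theta$,
\[
\rho^{-1}|P||dw_0|\le\tfrac34w|P|^2+\tfrac13|d\log w_0|^2,\qquad\rho^{-1}|P||dw_1|\le\tfrac18w|P|^2 .
\]
The remaining terms equal $(\rho-1)\big(\frac18(\rho+1)|P|^2-2\|dP\|\big)$. They are nonnegative where $|\Phi'-y|\ge R_0$, and also where $w_1\ne0$. Elsewhere $P=\Phi'-y$ and $\|dP\|\le C$. With $\rho_0=\sqrt{1+w_0}$, this gives
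\begin{equation}\label{eq:loss}
\cP(\hat\Phi)\ge\cP(P)-\tfrac13|d\log w_0|^2-U_y,\qquad U_y=C(\rho_0-1)\mathbf 1_{\{|\Phi'-y|^2\le C/\rho_0\}} .
\end{equation}

We now absorb the two error terms. On $\Sigma\cap D$,
\[
\Delta_\varphi d_i^{3-d}\le-(d-3)d_i^{1-d}+Cd_i^{2-d}\le C .
\]
Thus $\Delta_\varphi w_0\le C\sqrt\theta\,w_0$, and integration by parts yields
\[
\int|d\log w_0|^2\zeta^2e^\varphi\le\int\big(4|d\zeta|^2+C\sqrt\theta\,\zeta^2\big)e^\varphi .
\]
The area bound gives $\int_{\Sigma\cap D}w_0\to0$ as $\theta\to0$. Since $\ell\le4$,
\[
\int_{\mathcal B}\int_{\Sigma\cap D}U_y^{d/2}\,dy\le C\int_{\Sigma\cap D}(\rho_0-1)^{d/2}\rho_0^{-(d-\ell)/2}\le C\int_{\Sigma\cap D}w_0^{\ell/4}\longrightarrow0 .
\]
So we can choose a generic $y\in\mathcal B$ for which $\|U_y\|_{L^{d/2}}$ is as small as we wish. The Michael--Simon inequality \cite{MS} gives $\|\zeta\|^2_{L^{2d/(d-2)}}\le C\int(|d\zeta|^2+\zeta^2)$, and hence $\int U_y\zeta^2e^\varphi\le o(1)\int(|d\zeta|^2+\zeta^2)e^\varphi$. Since $2+\frac43<4$, it follows from \eqref{eq:stability2} and \eqref{eq:loss} that
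\begin{equation}\label{eq:final}
\int\Big(4|d\zeta|^2+\big(S(\hat\Sigma,\varphi)+\cP(\hat\Phi)-V\big)\zeta^2\Big)e^\varphi\ge\beta\int\zeta^2e^\varphi
\end{equation}
for all $\zeta\in C_c^\infty(\hat\Sigma)$.

\medskip\noindent\emph{Step 3: the new weight.}
Inequality \eqref{eq:final} now holds in all cases; if $j=1$, take $\hat\Sigma=\Sigma$ and $\hat\Phi=0$. Let $v$ be the coefficient of $\zeta^2$ on its left side, and choose a smooth function $v_1$ with $v-\beta<v_1<v$. There is a smooth $\zeta>0$ with $-4\Delta_\varphi\zeta+v_1\zeta\ge0$. On a compact component we take the first eigenfunction, and on a noncompact one we take the positive solution given by \cite{FCS}. By \eqref{eq:weight}, the triple $(\hat\Sigma,\varphi+2\log\zeta,\hat\Phi)$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
Let $k=\dim N$, and choose $\beta>0$ with $S(g,\varphi)>V+\beta+|df|^2$. On a coordinate ball $U=\{|x|<1\}$ in $N$, put $\Phi_0(x)=x/(1-|x|^2)^2$. This is a diffeomorphism onto $\bR^k$, with $|d\Phi_0|=o(|\Phi_0|^2)$ at infinity. In particular $|d\Phi_0|\le C(|\Phi_0|^2+\beta)$. Apply Theorem \ref{thm:deform} with $V+\beta$ in place of $V$. If $\sup|df'|$ is small enough, then $\cP(\Phi_0\circ f')\ge-\beta$. Thus $(f'^{-1}(U),\varphi',\Phi_0\circ f')$ is an admissible triple in $(M,g')$, and its class is that of a fiber of $f$. Now apply Proposition \ref{prop:slicing} $k$ times.
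\end{proof}

\section{The Systolic Inequality for Closed Manifolds}\label{sec:closed}
From now on, $N$ is a model base. For $\ve>0$, the metric $\ric_N+\ve g_N$ is obtained locally by rescaling the factors of a Riemannian product. It has nonnegative sectional curvature, and its Ricci tensor is $\ric_N$. It therefore satisfies \eqref{eq:star}. Taking $\ve$ small, we see that
\begin{equation}\label{eq:model}
\text{the conclusion of Theorem \ref{thm:descent} holds for every smooth }V<Q .
\end{equation}

\begin{proposition}\label{prop:closed}
In the setting of Theorem \ref{thm:closed}, suppose that $Q>0$. Then
\[
\inf\Big\{\int_\Sigma Q:\Sigma\text{ is an embedded $2$-sphere with }\int_\Sigma\Omega\ne0\Big\}\le8\pi .
\]
\end{proposition}

\begin{proof}
Apply \eqref{eq:model} with $V=\theta Q$, where $0<\theta<1$. The integral of $\Omega$ over a regular fiber of $f$ is nonzero. So the resulting surface has a component $\Sigma$ with $\int_\Sigma\Omega\ne0$. Since $\hat g\ge g|_\Sigma$, the Gauss--Bonnet theorem gives
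\[
0<\theta\int_\Sigma Q\,d\vol_g\le\int_\Sigma S(\hat g,\psi)\,d\vol_{\hat g}\le4\pi\chi(\Sigma).
\]
Thus $\Sigma$ is a sphere, and we let $\theta\to1$.
\end{proof}

This proves the inequality in Theorem \ref{thm:closed}.

\begin{proof}[Proof of Corollary \ref{cor:product}]
Taking products with $N$ shows that the left side is at least the right side. Conversely, let $(F,f):M\to Y\times N$ be a $1$-Lipschitz representative of $a\times[N]$ with $S(g,\varphi)\ge s$. Then $Q\ge s-R_N$, and $F$ maps the class of a fiber of $f$ to $a$. Applying \eqref{eq:model} to each component of $M$ gives $\Sc^\rtimes(a)\ge s-R_N$.
\end{proof}

\section{The Equality Case of Theorem \ref{thm:closed}}\label{sec:closed-rigid}
We use Proposition \ref{prop:closed} for nearby data to derive Euler--Lagrange equations, and then apply the Bochner formula. Let $TN=T_+\oplus T_0$ be the parallel orthogonal splitting with $T_0=\ker\ric_N$, and write $df=d_+f+d_0f$. Since $K_N\ge0$, the bundle $T_0$ corresponds to the Euclidean factor of $\tilde N$.

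\begin{lemma}\label{lem:split}
Let $M^n$ be compact and connected, possibly with boundary. Suppose that every map homotopic to $f:M\to N^{n-2}$ is surjective. Assume that $d_+f$ is coclosed and that $\ric_M=f^*\ric_N+\Pi$ with $\Pi\ge0$. Along the boundary, assume that $d_+f(\eta)=0$ and $h_{\p M}\ge0$. Then $M$ is covered by a Riemannian product $F^2\times\tilde N$, where $F$ is compact and connected and the de Rham factors of $\tilde N$ may be rescaled. On the factor $F$ we have $\ric_M=\Pi$, and $\Pi$ and $h_{\p M}$ vanish on the factor $\tilde N$.
\end{lemma}

\begin{proof}
For a section $\xi$ of $f^*T_0$, replacing $f$ by $\exp_f\xi$ adds $\nabla\xi$ to $d_0f$ and does not affect $d_+f$ or $f^*\ric_N$. Choose $\xi$ to minimize $\int_M|d_0f+\nabla\xi|^2$. Then $f$ is harmonic and $df(\eta)=0$. Equip $N$ with the parallel metric $\bar g=\ric_N+g_N|_{T_0}$, and let $\bar R$ be its curvature tensor. The Bochner formula gives
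\[
\int_M\Big(|\nabla df|^2+\la\ric_M,f^*\bar g\rg-\sum_{i,j}f^*\bar R(e_i,e_j,e_j,e_i)\Big)+\int_{\p M}\la h_{\p M},f^*\bar g\rg=0 .
\]
By \eqref{eq:star} for the factor $T_+$, the curvature sum is at most $|f^*\ric_N|^2$. On the other hand, $\la\ric_M,f^*\bar g\rg\ge|f^*\ric_N|^2+\la\Pi,f^*\bar g\rg$. Hence $\nabla df=0$, and $\Pi$ and $h_{\p M}$ vanish on $(\ker df)^\perp$.

Since $f$ is surjective and has constant rank, it is a submersion. The distribution $(\ker df)^\perp$ is parallel and tangent to $\p M$. It is thus a flat connection on the fibration $f$, with isometric parallel transport. The pullback of the fibration to $\tilde N$ is a Riemannian product, in which $\tilde N$ carries a parallel metric. Such a metric is obtained, up to isometry, by rescaling the de Rham factors.
\end{proof}

Suppose now that $s\mathscr A(M,g)=8\pi$, where $s=\inf_MQ>0$. Consider variations
\begin{equation}\label{eq:variation}
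g_\tau=g+\tau v,\qquad\varphi_\tau=\varphi+\tau\big(\psi-\tfrac12\tr v\big),\qquad f_\tau=\exp_f(\tau\xi).
\end{equation}
The linearization of scalar curvature gives
\begin{equation}\label{eq:Qdot}
\begin{split}
\dot Q={}&-2\Delta_\varphi\psi+\dv_\mu\dv_\mu v-\la\ric_M-D^2\varphi-f^*\ric_N,v\rg\\
&-2\tr_g\ric_N(df,\nabla\xi).
\end{split}
\end{equation}
Let $\mathcal K$ be the compact space of tangent $2$-planes $P$ at points where $Q=s$. No function $\dot Q+\frac s2\tr_Pv$ is positive on all of $\mathcal K$. Otherwise, for some $b>0$ and all small $\tau>0$, we would have $Q_\tau\,d\vol_{g_\tau}\ge(s+b\tau)\,d\vol_g$ on every surface. This would contradict Proposition \ref{prop:closed}.

These functions form a linear space. By the Hahn--Banach theorem, some probability measure on $\mathcal K$ annihilates all of them. Its projection to $M$ annihilates $\Delta_\varphi\psi$ for every $\psi$, so the projection is a multiple of $\mu$. In particular $Q\equiv s$. Varying $\xi$ and $v$ now gives
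\[
\dv_\mu d_+f=0,\qquad\ric_M-D^2\varphi=f^*\ric_N+\Pi .
\]
Here $\Pi$ is $s/2$ times an average of orthogonal projections onto $2$-planes. Thus $\Pi\ge0$ and $\tr\Pi=s$. Taking the trace and using $Q=s$, we find $\Delta e^\varphi=0$. Hence $\varphi$ is constant. Lemma \ref{lem:split} applies, and the surface $F$ has Gauss curvature $s/2$. This completes the proof of Theorem \ref{thm:closed}.

\section{The Systolic Inequality for Manifolds with Boundary}\label{sec:boundary}

\begin{proposition}\label{prop:boundary}
In the setting of Theorem \ref{thm:boundary}, suppose that $Q\ge0$ and $H_\varphi>0$. Then
\[
\mathscr L:=\inf\Big\{\int_\gamma H_\varphi:\gamma\subset\p M\text{ is a closed curve with }\int_\gamma\Xi\ne0\Big\}\le2\pi .
\]
\end{proposition}

\begin{proof}
We add to $\varphi$ an arbitrarily small positive multiple of a solution of $\Delta_\varphi\psi=-1$. This reduces the claim to the case $Q>0$. Write $g=ds^2+g_s$ on a collar $[0,3s_0)\times\p M$. Let $H_s=-\dv_\mu\p_s$, so that $H_0=H_\varphi$. Let $Q_s^\top$ be the quantity $Q$ of the level set $\{s\}\times\p M$, with the restrictions of $\varphi$ and $f$. Given $\theta<1$, take $s_0$ so small that $H_s\ge\theta H_0$ and $g_s\ge\theta^2g_0$ on the collar.

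Let $t$ be the signed collar coordinate on the double of $M$. Choose a smooth even function $s(t)$ with
\[
s(t)=\ve\log\big(2\cosh(t/\ve)\big)\ \text{ for }|t|\le s_0,\qquad s(t)=|t|\ \text{ for }|t|\ge2s_0,
\]
which converges smoothly to $|t|$ on $\{|t|\ge s_0\}$ as $\ve\to0$. The metric $dt^2+g_{s(t)}$, the function $\varphi(s(t),\cdot)$ and the map $f(s(t),\cdot)$ extend to smooth data on the double. By \eqref{eq:foliation}, their quantity $Q$ on the collar is
\[
Q_\ve=(s')^2Q+\big(1-(s')^2\big)Q^\top_s+2s''H_s .
\]
For $|t|\le s_0$ we have $1-(s')^2=\ve s''$. So, for small $\ve$, we get $Q_\ve>0$ everywhere and $Q_\ve\ge2\theta^2s''H_0$ for $|t|\le s_0$.

Put $\Omega=\chi(t)\,dt\wedge\Xi$, where $\chi\in C_c^\infty(-s_0,s_0)$ has integral one. This form satisfies the hypothesis of Theorem \ref{thm:closed} on the double. Let $\Sigma$ be a sphere with $\int_\Sigma\Omega\ne0$. By Stokes' theorem, $\Xi$ has nonzero integral over each regular level of $t|_\Sigma$ in $(-s_0,s_0)$, and hence over one of its components. The coarea formula gives
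\[
\int_\Sigma Q_\ve\ge2\theta^3\mathscr L\int_{-s_0}^{s_0}s''\,dt=4\theta^3\tanh(s_0/\ve)\,\mathscr L .
\]
Apply Proposition \ref{prop:closed}, and let $\ve\to0$ and then $\theta\to1$.
\end{proof}

This proves the inequality in Theorem \ref{thm:boundary}.

\section{The Equality Case of Theorem \ref{thm:boundary}}\label{sec:boundary-rigid}
Suppose that $s\,\sigma(M,g)=2\pi$, where $s=\inf_{\p M}H_\varphi$. Let $\mu_\p$ be the weighted measure on $\p M$. Under the variation \eqref{eq:variation}, the linearization of mean curvature gives
\begin{equation}\label{eq:Hdot}
2\dot H_\varphi=2\p_\eta\psi-\la h_{\p M},v\rg-(\dv_\mu v)(\eta)-\dv_{\mu_\p}\big(v(\eta,\cdot)^\top\big).
\end{equation}
Let $\mathcal K$ be the disjoint union of $\{Q=0\}$ and the set of unit vectors $e$ tangent to $\p M$ at points where $H_\varphi=s$. To each variation we assign the function on $\mathcal K$ that equals $\dot Q$ on the first part and $2\dot H_\varphi+s\,v(e,e)$ on the second. None of these functions is everywhere positive. Otherwise, for some $b>0$ and all small $\tau>0$, we would have $Q_\tau>0$, and the new integral of $H_\varphi$ along any boundary curve would be at least $s+b\tau$ times its original length. This would contradict Proposition \ref{prop:boundary}.

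As before, some probability measure on $\mathcal K$ annihilates all these functions. Let $m$ and $m_\p$ be the projections of its two parts to $M$ and $\p M$. Varying $\psi$ gives
\[
\int_M\Delta_\varphi\psi\,dm=\int_{\p M}\p_\eta\psi\,dm_\p .
\]
By the solvability of the Neumann problem, $(m,m_\p)$ is a positive multiple of $(\mu,\mu_\p)$. In particular $Q\equiv0$ and $H_\varphi\equiv s$. The divergence terms in \eqref{eq:Qdot} and \eqref{eq:Hdot} cancel upon integration. Varying $\xi$ and $v$ therefore gives
\[
\dv_\mu d_+f=0,\qquad\ric_M-D^2\varphi=f^*\ric_N\qquad\text{on }M,
\]
and
\[
d_+f(\eta)=0,\qquad h_{\p M}\ge0,\qquad\tr h_{\p M}=s\qquad\text{on }\p M .
\]
Comparing the traces with $Q=0$ and $H_\varphi=s$, we find $\Delta e^\varphi=0$ and $\p_\eta\varphi=0$. Hence $\varphi$ is constant. Lemma \ref{lem:split} applies with $\Pi=0$. The surface $F$ is compact and flat, and its boundary is nonempty with geodesic curvature $s$. By the Gauss--Bonnet theorem, $F$ is a disk with boundary length $2\pi/s$, and its developing map identifies it with $B^2(1/s)$. This completes the proof of Theorem \ref{thm:boundary}.

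\appendix
\section{Stabilized Scalar Curvature under a Graph Deformation}\label{sec:appendix}
We use the notation of \eqref{eq:step}. The first lemma is the graph comparison of \cite{OA2}, with the full Hessian term retained.

\begin{lemma}\label{lem:identity}
For every profile $c$ and every $u\in C^\infty(M)$,
\[
S(g^+,\varphi^+)-S(g,\varphi)\ge tp^2+2tc(s)W^{-1}\la du,dp\rg+tc(s)^2W^{-4}|D^2u|^2 .
\]
\end{lemma}

\begin{proof}
Both sides are continuous, and they vanish on the interior of $\{du=0\}$. So we may work where $s>0$. Let $\nu=\nabla u/s$ and $H=\dv_\mu\nu$. Let $h$ be the second fundamental form of a level set $\Sigma$ of $u$, and let $d^\top$ denote tangential differentiation. The Gauss equation and the variation formula for mean curvature, with lapse $1/s$, give
\begin{equation}\label{eq:foliation}
S(g,\varphi)=S(\Sigma,\varphi-\log s)-|d^\top\log s|^2-|h|^2+H^2-2\dv_\mu(H\nu).
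\end{equation}
Put $l=1/W$ and $k=\sqrt t\,c(s)s/W$, so that $k^2+l^2=1$. The deformation does not change $\mu$, the metric of $\Sigma$, or $\varphi-\log s$. It multiplies $s$, $\nu$ and $h$ by $l$. Put $H^+=\dv_\mu(l\nu)$ and $P=\dv_\mu(k\nu)=\sqrt t\,p$. Then
\[
H=kP+lH^+,\qquad P^2+(H^+)^2=H^2+\nu(k)^2/l^2 .
\]
Subtracting the two instances of \eqref{eq:foliation}, we obtain
\[
S(g^+,\varphi^+)-S(g,\varphi)=P^2+2k\nu(P)+k^2|h|^2+\frac{\nu(k)^2}{l^2}+|d^\top\log s|^2-|d^\top\log(ls)|^2 .
\]
Let $b=1+sc'(s)/c(s)\in[1,2]$. Then $dk/ds=\sqrt t\,c(s)b\,l^3$ and $d\log l=-bk^2d\log s$. The last four terms therefore equal
\[
tc(s)^2l^2\Big(\big|D^2u|_{T\Sigma}\big|^2+b^2l^2D^2u(\nu,\nu)^2+b(2-bk^2)|d^\top s|^2\Big).
\]
Since $b(2-bk^2)\ge2l^2$, this is at least $tc(s)^2l^4|D^2u|^2$.
\end{proof}

\begin{lemma}\label{lem:existence}
Let $M$ be closed, $w\in C^\infty(M)$, and $t,\varrho>0$. Then the equation $tp=\varrho\tan((u-w)/\varrho)$ has a smooth solution with $|u-w|<\pi\varrho/2$.
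\end{lemma}

\begin{proof}
We use the continuity method, replacing $w$ by $\tau w$ for $\tau\in[0,1]$. For $\tau=0$, the function $u=0$ is a solution. With $k$ as above, we have $0\le k<1$ and $dk/ds>0$, so the equation is elliptic. Its linearization is invertible by the maximum principle.

At a maximum or minimum of $u-\tau w$, ellipticity lets us compare $p$ with the corresponding expression for $\tau w$. This keeps $|u-\tau w|$ uniformly below $\pi\varrho/2$. At a positive maximum of $s$, the Bochner formula gives
\[
\la du,dP\rg=k\tr_{\nu^\perp}D^2s+s\frac{dk}{ds}D^2s(\nu,\nu)-\frac ks\Big(|D^2u|^2+(\ric-D^2\varphi)(\nabla u,\nabla u)\Big)\le Cs,
\]
where $C$ depends only on $(g,\varphi)$. If $s\ge|dw|$ at this point, the equation gives $\la du,dP\rg\ge s(s-|dw|)/\sqrt t$. Hence $s\le\sup|dw|+C\sqrt t$ on $M$. The equation is therefore uniformly elliptic along the path. The H\"older gradient estimate \cite[Theorem 13.1]{GT} and Schauder theory complete the proof.
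\end{proof}

\end{document}
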